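# BRILL–NOETHER THEORY FOR MULTIPLES OF THE POLARIZATION ON A K3 SURFACE

Claude

*Autonomous unpublished manuscript*

**Introduction.** In this note we determine which linear series exist on the smooth curves of a K3 surface of Picard number one and degree at least four. Let $S$ be such a surface, with ample generator $H$. Lazarsfeld [L] proved that a smooth curve of genus $g$ in $|H|$ carries a $g^r_d$ exactly when $\rho=g-(r+1)(g-d+r)$ is non-negative. The curves in $|nH|$ with $n\ge2$ are Brill–Noether special, and it is natural to ask what replaces his theorem for them.

A related question of long standing is whether all smooth curves in one linear system on a K3 surface carry the same types of special divisors. Harris and Mumford raised it for the gonality, and Donagi and Morrison [DM] found a counterexample on a double plane. Green and Lazarsfeld [GL] proved that the Clifford index is constant, and the case of the gonality was settled by Ciliberto and Pareschi [CP] and by Knutsen [K]. There are dimension estimates for pencils [AF], and partial results for $r=2$ [LC] and $r=3$ [AH]. Farkas, Feyzbakhsh and Rojas [FFR] treat all $r$ for a primitive class on certain elliptic K3 surfaces. For $|nH|$ and arbitrary $r$, neither the existence of a $g^r_d$ nor its constancy seems to have been decided.

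We answer both questions for all $n$, $r$ and $d$. A smooth curve $C\in|nH|$ carries a special $g^r_d$ if and only if $(r+1,\,n,\,g-d+r)$ is a sum of triples of positive integers, each having non-negative Brill–Noether number. For general $C$, the dimension of $W^r_d(C)$ is the largest possible sum of these numbers. In particular, existence does not depend on $C$.

The precise statement appears in §1. In §2 we obtain the upper bound from the fact that the Picard varieties of the curves in $|nH|$ are Lagrangian for Mukai's symplectic form. In §3 we construct the predicted series by gluing line bundles on a reducible member of $|nH|$ and then smoothing. The last section discusses the hypotheses and some open questions.

We work over $\mathbf C$. Until §4, $S$ is a K3 surface with $\operatorname{Pic}(S)=\mathbf Z\cdot H$, where $H$ is ample and $H^2\ge4$. Then $H$ is very ample [SD]. The empty set has dimension $-\infty$.

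## §1. The Statement, and Two Numerical Lemmas.

For $n\ge1$ put $g_n=\frac12n^2H^2+1$. This is both the genus of the curves in $|nH|$ and the dimension of $|nH|$. Given triples of integers $v=(k,n,s)$ and $v'=(k',n',s')$ with $n,n'\ge1$, set
$$\rho(v)=g_n-ks,\qquad \langle v,v'\rangle=nn'H^2-ks'-k's .$$
Then $2\rho(v)=\langle v,v\rangle+2$, and
$$\rho(v+v')=\rho(v)+\rho(v')+\langle v,v'\rangle-1. \tag{1.1}$$

We call $v$ *positive* if $k,n,s\ge1$. For positive $v$ and a smooth curve $C\in|nH|$, write
$$W(C,v)=\{A\in\operatorname{Pic}(C)\mid \chi(A)=k-s,\ h^0(A)\ge k\}.$$
Thus $W(C,v)=W^r_d(C)$, where $k=r+1$ and $s=g_n-d+r$, and $\rho(v)$ is the usual Brill–Noether number. (When $s\le0$ one has $W^r_d(C)=\operatorname{Pic}^d(C)$, so only positive triples are of interest.)

A *splitting* of $v$ is an expression
$$v=v_1+\dots+v_t,\qquad t\ge1,$$
in which each $v_i$ is positive and $\rho(v_i)\ge0$. Define
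$$\rho_S(v)=\max\ \{\rho(v_1)+\dots+\rho(v_t)\},$$
the maximum being taken over all splittings. If there are none, put $\rho_S(v)=-\infty$.

**Theorem 1.2.** *Let $v=(k,n,s)$ be a positive triple, and let $C\in|nH|$ be any smooth curve.*

*(i) $W(C,v)$ is non-empty if and only if $v$ has a splitting.*

*(ii) One has $\dim W(C,v)\ge\rho_S(v)$, with equality when $C$ is general in $|nH|$.*

**Corollary 1.3.** *If one smooth curve in $|nH|$ carries a $g^r_d$, then they all do.* ∎

**Example 1.4.** For $n=1$ only $t=1$ is possible, and one recovers the Brill–Noether theorem for $|H|$. For $0<j<n$, the splitting $(g_j,j,1)+(1,n-j,g_{n-j})$ accounts for $\mathcal O_C(jH)$. The splitting $(1,1,g_1)+(1,n-1,g_{n-1})$ gives the familiar pencils of degree $(n-1)H^2$.

Suppose that $H^2=4$ and $n=2$, so that $g_1=3$ and $g_2=9$. For general $C$ one finds:

| locus | $v$ | $\rho(v)$ | a best splitting | dimension |
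|---|---|---|---|---|
| $W^1_4$ | $(2,2,6)$ | $-3$ | $(1,1,3)+(1,1,3)$ | $0$ |
| $W^1_6$ | $(2,2,4)$ | $1$ | $(1,1,2)+(1,1,2)$ | $2$ |
| $W^2_6$ | $(3,2,5)$ | $-6$ | none | empty |
| $W^2_7$ | $(3,2,4)$ | $-3$ | $(1,1,3)+(2,1,1)$ | $1$ |

Denote by $w(v)$ the dimension of $W(C,v)$ for general $C\in|nH|$. The loci $W(C,v)$ form a proper family over the smooth curves in $|nH|$, so $\dim W(C,v)\ge w(v)$ for every smooth $C$. It therefore suffices to prove the "only if" part of (i), together with the equality $w(v)=\rho_S(v)$.

We record two elementary facts about $\rho_S$. The first will take care of base points.

**Lemma 1.5.** *For positive $v=(k,n,s)$,*
$$\rho_S(v)\ge\rho_S(k,n,s+1)+1\qquad\text{and}\qquad\rho_S(v)\ge\rho_S(k+1,n,s)+1 .$$

*Proof.* By symmetry it is enough to treat the first inequality. Take a splitting of $(k,n,s+1)$ into triples $v_i=(k_i,n_i,s_i)$. If some $s_i\ge2$, lower it by one. This raises $\rho(v_i)$ by $k_i\ge1$.

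Otherwise $t=s+1\ge2$. In that case replace $v_1$ and $v_2$ by $(k_1+k_2,\,n_1+n_2,\,1)$, which raises the sum of the Brill–Noether numbers by $n_1n_2H^2-1\ge1$. ∎

The second produces a splitting from the numerical data of a filtration.

**Lemma 1.6.** *Let $v=v_1+\dots+v_t$, where $v_i=(k_i,n_i,s_i)$. Assume that:*

*(a) $k_i\ge1$, $n_i\ge1$ and $\rho(v_i)\ge0$ for all $i$;*

*(b) $n_1/k_1\ge\dots\ge n_t/k_t$;*

*(c) $s_j+\dots+s_t\ge1$ for all $j$.*

*Then $v$ has a splitting, and $\rho_S(v)\ge\sum\rho(v_i)$.*

*Proof.* We argue by induction on $t$. If all the $s_i$ are positive, we already have a splitting. Suppose that $s_i\le0$. Then $i<t$ by (c). By (a) and (b),
$$k_is_{i+1}\le\frac{k_i}{k_{i+1}}\,g_{n_{i+1}}\le\frac{n_i}{n_{i+1}}\,g_{n_{i+1}}=\frac12n_in_{i+1}H^2+\frac{n_i}{n_{i+1}} .$$
Since $H^2\ge4$, this gives
$$\langle v_i,v_{i+1}\rangle\ge\frac12n_in_{i+1}H^2-\frac{n_i}{n_{i+1}}\ge n_i\ge1 .$$
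Hence $\rho(v_i+v_{i+1})\ge\rho(v_i)+\rho(v_{i+1})$ by (1.1). Replacing these two adjacent terms by their sum preserves (a), (b) and (c), and lowers $t$. ∎

## §2. The Symplectic Form and the Upper Bound.

This section is devoted to the following statement.

**Proposition 2.1.** *Let $v$ be positive. If $W(C,v)\ne\emptyset$ for some smooth $C\in|nH|$, then $v$ has a splitting. Moreover $w(v)\le\rho_S(v)$.*

We first recall three facts. For a sheaf $G$ on $S$ with $c_1(G)=nH$, put
$$v(G)=(\operatorname{rk}G,\ n,\ \chi(G)-\operatorname{rk}G).$$

**(A)** By Mukai [M], the moduli space $\mathrm{Spl}$ of simple sheaves on $S$ is smooth, of dimension $2\rho(v(G))$ at $[G]$. In particular $\rho(v(G))\ge0$ when $G$ is simple. The pairing $(a,b)\mapsto\operatorname{tr}(a\circ b)$ on $\operatorname{Ext}^1(G,G)$ defines a symplectic form $\omega$ on $\mathrm{Spl}$.

**(B)** Let $P$ be the relative Picard variety of degree $d$ over the smooth curves in $|nH|$. It is an open subset of $\mathrm{Spl}$, and each fibre $\operatorname{Pic}^d(C)$ is Lagrangian [DEL, Lemma 1.3].

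**(C)** Let $T$ be a smooth affine variety, and let $\mathcal G$ be a $T$-flat sheaf on $T\times S$. The class $\operatorname{ch}_2(\mathcal G)\in H^2(T\times S,\Omega^2)$ has a Künneth component in $H^0(T,\Omega^2_T)\otimes H^2(S,\mathcal O_S)$. This is a two-form $\omega_{\mathcal G}$ on $T$. If the sheaves $\mathcal G_t$ are simple, then $\omega_{\mathcal G}$ is the pull-back of $\omega$, up to a universal non-zero constant which we suppress [HL, §§10.1–10.4]. From the definition, $\omega_{\mathcal G}$ is additive in exact sequences, and is unchanged when a vector bundle is replaced by its dual.

Say that $A\in W(C,v)$ is *primitive* if $h^0(A)=k$ and both $A$ and $K_C\otimes A^{-1}$ are globally generated. Following [L], define a vector bundle $E$ of rank $k$ on $S$ by
$$0\longrightarrow E^*\longrightarrow H^0(A)\otimes\mathcal O_S\longrightarrow A\longrightarrow0. \tag{2.2}$$
The dual sequence is
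$$0\longrightarrow H^0(A)^*\otimes\mathcal O_S\longrightarrow E\longrightarrow K_C\otimes A^{-1}\longrightarrow0 .$$
These sequences show that $E$ is globally generated, that $H^1(E)=H^2(E)=0$, and that $v(E)=v$.

Refining the Harder–Narasimhan filtration of $E$ gives
$$0=E_0\subset E_1\subset\dots\subset E_t=E, \tag{2.3}$$
where the quotients $G_i=E_i/E_{i-1}$ are torsion-free and slope-stable, with non-increasing slopes. Filtrations of this kind are also the basis of the parameter counts in [AF] and [LC].

**Lemma 2.4.** *The triples $v_i=v(G_i)$ satisfy the hypotheses of Lemma 1.6.*

*Proof.* Let $Q\ne0$ be a torsion-free quotient of $E$, of rank $m$. It is globally generated, and it is not a trivial bundle because $H^2(Q)=0$. Hence $h^0(Q)\ge m+1$.

Furthermore $c_1(Q)$ is a positive multiple of $H$. Indeed, $m$ general sections give an injection $\mathcal O_S^m\to Q$, whose determinant is a non-zero section of $\det Q$. If $c_1(Q)=0$, then $\mathcal O_S^m\to Q^{**}$ is an isomorphism, and $Q$ is trivial.

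Taking $Q=G_t$, we see that all the $G_i$ have positive slope. They are simple, so (a) follows from (A). Condition (b) holds by construction.

By stability, $H^2(G_i)=\operatorname{Hom}(G_i,\mathcal O_S)^*=0$ for all $i$, and hence $H^2(E_{j-1})=0$. It follows that $Q=E/E_{j-1}$ has $H^1(Q)=H^2(Q)=0$. Therefore
$$s_j+\dots+s_t=h^0(Q)-\operatorname{rk}Q\ge1,$$
which is (c). ∎

The main point is that a family of primitive line bundles on a general curve has at most half as many moduli as the factors $G_i$. This use of a two-form to bound a dimension is in the tradition of Mumford [Mu].

**Lemma 2.5.** *For general $C\in|nH|$, the primitive line bundles in $W(C,v)$ form a set of dimension at most $\rho_S(v)$.*

*Proof.* The pairs $(C,A)$ with $A$ primitive form a locally closed subset of $P$. Let $Z$ be one of its components dominating $|nH|$, say with general fibre of dimension $e$. We must show that $e\le\rho_S(v)$.

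Choose the filtration (2.3) over the geometric generic point of $Z$, and spread it out. We obtain a smooth affine variety $T$, étale over the smooth locus of $Z$ and smooth over $|nH|$, over which (2.2) and (2.3) exist in flat families $\mathcal A$, $\mathcal E$, $\mathcal G_i$. After shrinking $T$, the members of each $\mathcal G_i$ are stable. They define a morphism
$$\phi:T\longrightarrow M=M(v_1)\times\dots\times M(v_t),$$
where $M(v_i)$ is the moduli space of stable sheaves with vector $v_i$. By (A), $M$ has a symplectic form $\omega_M$, and $\dim M=2\sum\rho(v_i)$. By (C),
$$\omega|_T=\omega_{\mathcal A}=-\omega_{\mathcal E}=-\sum\omega_{\mathcal G_i}=-\phi^*\omega_M. \tag{2.6}$$

Fix a point of $T$, lying over $(C,A)$. Inside the tangent space of $P$ at $(C,A)$, let $\Theta$ be the tangent space of $T$, and let $\Pi$ be that of $\operatorname{Pic}^d(C)$. Since $T$ is smooth over $|nH|$, the sum $\Theta+\Pi$ is the whole tangent space, and $\dim(\Theta\cap\Pi)=e$.

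Suppose that $\xi\in\Theta\cap\Pi$ and $d\phi(\xi)=0$. Then $\xi$ is $\omega$-orthogonal to $\Theta$ by (2.6), and to $\Pi$ by (B). Thus $\xi=0$. So $d\phi$ is injective on $\Theta\cap\Pi$. Its image is isotropic, again by (2.6) and (B). Hence
$$e\le\tfrac12\dim M=\sum\rho(v_i)\le\rho_S(v),$$
the last inequality coming from Lemmas 2.4 and 1.6. ∎

*Proof of Proposition 2.1.* The locus $W(C,v)$ is empty if $k>g_n$ or $s>g_n$, so we may use descending induction on $k+s$. Put $v'=(k,n,s+1)$ and $v''=(k+1,n,s)$.

Let $A\in W(C,v)$. If $h^0(A)>k$, or if $A$ has a base point, then $A(-x)\in W(C,v')$ for some $x\in C$. If $h^0(A)=k$ and $K_C\otimes A^{-1}$ has a base point $x$, then $A(x)\in W(C,v'')$. So the non-primitive line bundles lie in
$$\bigl(W(C,v')+C\bigr)\ \cup\ \bigl(W(C,v'')-C\bigr).$$
For these, both assertions follow from the induction hypothesis and Lemma 1.5. For the primitive ones, they follow from Lemmas 1.6, 2.4 and 2.5. ∎

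## §3. Gluing Linear Series.

The lower bound rests on a superadditivity property of $w$.

**Proposition 3.1.** *If $v_1$ and $v_2$ are positive triples, then*
$$w(v_1+v_2)\ge w(v_1)+w(v_2).$$

Granting this, the Theorem follows at once. The existence theorem of Kempf and Kleiman–Laksov [ACGH, Chapter V] says that $w(v_i)\ge\rho(v_i)$ whenever $v_i$ is positive and $\rho(v_i)\ge0$. Hence $w(v)\ge\sum\rho(v_i)$ for every splitting of $v$. Together with Proposition 2.1, this gives $w(v)=\rho_S(v)$.

To prove the Proposition we need a way of moving a curve without losing sections of a line bundle on it. The following is a form of the Grassmannian construction of [L] that allows nodes and base points.

**Lemma 3.2.** *Let $C_0\in|nH|$ be a nodal curve, and let $A$ be a line bundle on it with $h^0(A)=k$ and $h^1(A)=s$. Then $(C_0,A)$ has a deformation $(C_V,A_V)$, parametrized by an open subset of a Grassmannian, such that $h^0(A_V)=k$ for all $V$. The derivative of $V\mapsto C_V$ at the origin is the multiplication map*
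$$\mu:H^0(A)\otimes H^0(K_{C_0}\otimes A^{-1})\longrightarrow H^0(K_{C_0})=T_{[C_0]}|nH| .$$

*Proof.* Put $B=K_{C_0}\otimes A^{-1}$. Then $\operatorname{Ext}^1_S(B,\mathcal O_S)=H^0(A)=H^1(B)^*$. Let $V_0=H^0(A)^*$, and form the universal extension
$$0\longrightarrow V_0\otimes\mathcal O_S\longrightarrow E\longrightarrow B\longrightarrow0 .$$
The sheaf $E$ need not be locally free, but $H^1(E)=H^2(E)=0$ and $H^0(E)/V_0=H^0(B)$.

For $V\in\operatorname{Gr}(k,H^0(E))$ near $V_0$, the map $V\otimes\mathcal O_S\to E$ is injective. So its cokernels $B_V$ form a flat family. Purity, and local generation by one element, are open conditions. Hence near $V_0$ each $B_V$ is a line bundle on a curve $C_V\in|nH|$. One has $H^0(B_V)=H^0(E)/V$ and $H^1(B_V)=V$, and we take $A_V=K_{C_V}\otimes B_V^{-1}$.

It remains to compute the derivative. Let $\sigma_1,\dots,\sigma_k$ be a basis of $H^0(A)$, with dual basis $e_1,\dots,e_k$ of $V_0$. Let $f$ be a local equation of $C_0$. Locally $E$ is generated by the $e_i$ and a lift $e$ of a generator of $B$, with the single relation
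$$fe=\sum\sigma_ie_i .$$
A tangent vector to the Grassmannian sends $e_i$ to a section $\tau_i\in H^0(B)$. In the corresponding cokernel over $\mathbf C[\epsilon]/(\epsilon^2)$ one has $e_i=-\epsilon\tau_ie$. The relation becomes $(f+\epsilon\sum\sigma_i\tau_i)\,e=0$, as required. ∎

The construction evidently works in families of pairs $(C_0,A)$ along which $h^0(A)$ is constant.

The image of $\mu$ is usually a proper subspace. However it will move as we vary the gluing of $A$ at the nodes, and the next lemma will show that it moves enough. We multiply vectors of $\mathbf C^N$ coordinatewise, and write $U^\perp$ for the annihilator of $U\subset\mathbf C^N$ under the standard bilinear form. Call $U$ *indecomposable* if the only $\lambda\in\mathbf C^N$ with $\lambda U\subset U$ are the constant vectors.

**Lemma 3.3.** *If $N\ge2$ and $U\subset\mathbf C^N$ is indecomposable, then*
$$m:U^\perp\times U\longrightarrow\Bigl\{z\in\mathbf C^N\ \Big|\ \sum z_i=0\Bigr\},\qquad (a,u)\longmapsto au,$$
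*is dominant.*

This can be deduced from theorems of Orlik–Terao [OT] and Crapo [Cr], but a direct argument is short.

*Proof.* By indecomposability, neither $U$ nor $U^\perp$ lies in a coordinate hyperplane. So we may restrict $m$ to the dense open set where $a$ and $u$ have no zero coordinate. There, put
$$\Gamma(a,u)=\{\lambda\in\mathbf C^N\mid\lambda a\in U^\perp,\ \lambda u\in U\}.$$
This space is the annihilator of $\operatorname{im}(dm)=U^\perp u+aU$. At the same time
$$\ker(dm)=\{(-\lambda a,\lambda u)\mid\lambda\in\Gamma(a,u)\}.$$

Let $F$ be a general fibre of $m$. By generic smoothness and the first description, $\Gamma$ is constant along $F$: it is the conormal space to the image of $m$. Now $u$ embeds $F$ in the torus $(\mathbf C^*)^N$. By the second description, the tangent spaces of $F$ are translates of $\Gamma$. Since $F$ is algebraic, $\Gamma$ must be the Lie algebra of a subtorus.

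There are only countably many subtori, so a single $\Gamma$ occurs for a Zariski-dense set of pairs $(a,u)$. Then $\Gamma\cdot U\subset U$, so $\Gamma$ consists of the constants. Hence the image of $m$ has dimension $N-1$. ∎

We turn to the gluing. Write $v_i=(k_i,n_i,s_i)$ and $v=v_1+v_2=(k,n,s)$. We may assume that $w(v_1)\ge0$ and $w(v_2)\ge0$.

Among the pairs $(C_i,A_i)$ with $C_i\in|n_iH|$ smooth and $A_i\in W(C_i,v_i)$, choose an irreducible component $Z_i$ which dominates $|n_iH|$ and has dimension $g_{n_i}+w(v_i)$. At a general point of $Z_i$ one has $h^0(A_i)=k_i$ and $h^1(A_i)=s_i$, because in this range no component of $W^r_d$ is contained in $W^{r+1}_d$ [ACGH, Chapter IV, Lemma 3.5]. Put $B_i=K_{C_i}\otimes A_i^{-1}$.

Take a general point of $Z_1\times Z_2$. Then $C_1$ and $C_2$ meet transversely in a set $X$ of $N=n_1n_2H^2$ points. None of these is a base point of any $A_i$ or $B_i$. Let
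$$\Lambda=\bigoplus_{x\in X}A_1|_x\otimes B_2|_x,$$
and let $U\subset\Lambda$ be the span of the vectors $(\sigma(x)\tau(x))_{x\in X}$, for $\sigma\in H^0(A_1)$ and $\tau\in H^0(B_2)$. Residues on $C_2$ give an identification
$$\Lambda^*=\bigoplus_{x\in X}\operatorname{Hom}\bigl(A_1|_x,\ A_2(X)|_x\bigr).$$
Choosing a basis of each summand of $\Lambda$, we may view $U$ and $U^\perp\subset\Lambda^*$ as subspaces of $\mathbf C^N$.

**Lemma 3.4.** *For a general point of $Z_1\times Z_2$, the subspace $U$ is indecomposable.*

*Proof.* We first check that $U\ne\Lambda$. Pick $\sigma'\in H^0(A_2)$ and $\tau'\in H^0(B_1)$ not vanishing on $X$. By adjunction,
$$K_{C_1}|_x=\mathcal O_S(C_1)|_x=\mathcal O_{C_2}(X)|_x .$$
So $a=(\sigma'(x)\tau'(x))_x$ is a non-zero element of $\Lambda^*$.

Let $\sigma$ and $\tau$ be as above. Since $H^1(\mathcal O_S)=0$, the section $\sigma\tau'\in H^0(K_{C_1})$ lifts to some $f\in H^0(\mathcal O_S(C_1))$, which we regard as a rational function on $S$. The pairing of $a$ with $(\sigma(x)\tau(x))_x$ is the sum of the residues of the meromorphic form $f\sigma'\tau$ on $C_2$. This sum is zero, so $a\in U^\perp$.

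Next, fix a general point of $Z_2$ and let the point of $Z_1$ vary. We claim that the monodromy on $X$ is the full symmetric group. Let $K$ be the function field of $|n_1H|$, and let $L/K$ be the Galois closure of the covering with fibres $C_1\cap C_2$. As $n_1H$ is very ample, the uniform position theorem [ACGH, Chapter III, §1] gives $\operatorname{Gal}(L/K)=S_N$. This extension is ramified only along the dual hypersurface of $C_2$.

The algebraic closure $K'$ of $K$ in $\mathbf C(Z_1)$ is ramified along finitely many hypersurfaces, which do not depend on $C_2$. By biduality, distinct curves have distinct dual hypersurfaces. So for general $C_2$ the extension $L\cap K'$ of $K$ is unramified in codimension one. By purity and the simple connectivity of projective space, it equals $K$. Hence the Galois group is still $S_N$ over $\mathbf C(Z_1)$, which proves the claim.

Finally, the $\lambda$ with $\lambda U\subset U$ form a subalgebra of $\mathbf C^X$. It consists of the functions constant on the blocks of some partition of $X$. This partition is preserved by monodromy, so it has either one block or $N$ blocks. In the second case $U$ would be a coordinate subspace. That is impossible, since $U\ne\Lambda$ and $U$ contains a vector with no zero coordinate. ∎

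*Proof of Proposition 3.1.* Put $C_0=C_1\cup C_2\in|nH|$, and take $a\in U^\perp$ with no zero coordinate. Use $a$ to glue $A_1$ to $A_2(X)$ along $X$. The result is a line bundle $A$ on $C_0$, with exact sequences
$$0\to A_2\to A\to A_1\to0,\qquad 0\to B_1\to K_{C_0}\otimes A^{-1}\to B_2\to0 .$$
The connecting map $H^0(A_1)\to H^1(A_2)=H^0(B_2)^*$ is given by
$$(\sigma,\tau)\longmapsto\sum_{x\in X}a_x\,\sigma(x)\tau(x).$$
It vanishes because $a\in U^\perp$. Thus $h^0(A)=k$ and $h^1(A)=s$, and every section of $A_1$ or of $B_2$ lifts to $C_0$.

Taking residues at the nodes, along the branch $C_2$, gives an exact sequence
$$0\to H^0(K_{C_1})\oplus H^0(K_{C_2})\to H^0(K_{C_0})\xrightarrow{\ \mathrm{res}\ }\Bigl\{z\in\mathbf C^X\ \Big|\ \sum z_x=0\Bigr\}\to0 .$$
The term on the left is the image of the derivative of the sum map $|n_1H|\times|n_2H|\to|nH|$. Since all sections of $A_1$ and $B_2$ lift, the map $\mu$ of Lemma 3.2 satisfies
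$$\operatorname{res}(\operatorname{im}\mu)=aU. \tag{3.5}$$

Now let the data vary. Let $Y$ be an irreducible variety parametrizing a general point of $Z_1\times Z_2$ together with a general $[a]\in\mathbf P(U^\perp)$. After shrinking and passing to an étale cover, we may assume that $Y$ is smooth and affine, and carries a family of the pairs $(C_0,A)$. Since $g_n=g_{n_1}+g_{n_2}+N-1$,
$$\dim Y=g_n+w(v_1)+w(v_2)-\dim U. \tag{3.6}$$
Once the components of $C_0$ are ordered, the pair $(C_0,A)$ determines $A_1$, $A_2$ and $[a]$. So the classifying map $Y\to\mathrm{Spl}$ is quasi-finite. Shrinking further, we may assume that its derivative is injective, and that $Y\to|n_1H|\times|n_2H|$ is smooth.

Apply Lemma 3.2 over $Y$. We get an open subset $\widetilde Y$ of a Grassmann bundle over $Y$, containing $Y$ as a section, and morphisms
$$\Phi:\widetilde Y\longrightarrow\mathrm{Spl},\qquad q:\widetilde Y\longrightarrow|nH|,$$
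given by $A_V$ and $C_V$. By (3.5), at a point $y\in Y$ with gluing vector $a$,
$$dq\,(T_y\widetilde Y)=\operatorname{res}^{-1}(aU). \tag{3.7}$$

We claim that $q$ is dominant. Let $R$ be the closure of its image. Since $\widetilde Y$ is smooth, each of the spaces (3.7) lies in the tangent cone of $R$ at $[C_0]$. Fix a general point of $Z_1\times Z_2$, and hence $C_0$, and let $a$ vary. By Lemmas 3.3 and 3.4, these spaces sweep out a dense subset of $T_{[C_0]}|nH|$. The tangent cone has the same dimension as $R$, so $R=|nH|$.

It remains to estimate the rank of $d\Phi$ at $y$. It is injective on $T_yY$, and $\operatorname{res}\circ\,dq$ vanishes on $T_yY$. On the other hand $\operatorname{res}\circ\,dq$ factors through $d\Phi$, and has rank $\dim U$ on $T_y\widetilde Y$. By (3.6),
$$\operatorname{rank}d\Phi\ \ge\ \dim Y+\dim U\ =\ g_n+w(v_1)+w(v_2).$$
The same bound then holds at a general point of $\widetilde Y$. At such a point $C_V$ is smooth, and $A_V\in W(C_V,v)$.

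We have thus found an irreducible family of pairs $(C,A)$ with $A\in W(C,v)$ which dominates $|nH|$ and has dimension at least $g_n+w(v_1)+w(v_2)$. As $\dim|nH|=g_n$, the Proposition follows. ∎

Theorem 1.2 is now proved.

## §4. Further Remarks and Questions.

The hypothesis $H^2\ge4$ cannot be dropped. If $H^2=2$, then
$$(2,3,7)=(1,1,2)+(1,2,5)$$
is a splitting, and it predicts a $g^1_4$ on the curves of genus $10$ in $|3H|$. Such pencils exist on the inverse images of smooth plane cubics, but not on the general curve. This is the example of Donagi and Morrison [DM]. What fails in our argument is the monodromy statement in Lemma 3.4, since neither $H$ nor $2H$ is very ample.

We have proved the dimension formula only for general $C$. For $n=1$ it holds for every smooth curve, by a theorem of Bayer [B], and one would like to know whether this remains so for $n\ge2$. On any smooth curve, the image of the map $\phi$ in Lemma 2.5 is still isotropic. The issue is whether $\phi$ can have fibres of positive dimension.

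It would also be interesting to treat surfaces of higher Picard number, where the middle entry of a triple becomes a divisor class. Suppose for instance that $S$ has an elliptic pencil $|F|$ with $C\cdot F=\kappa$. The decomposition
$$(k,C,s)=(k-\ell,\ C-\ell F,\ s-\ell)+\ell\cdot(1,F,1)$$
has total Brill–Noether number $\rho(g,r-\ell,d)-\ell\kappa$. These are the numbers that occur in the theorem of Pflueger [P] and Jensen–Ranganathan [JR] on general $\kappa$-gonal curves, which was reproved on K3 surfaces in [FFR]. So one may hope for a common generalization. It would require a substitute for Lemma 1.6, and some account of rational and hyperelliptic curves on $S$.
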